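\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint,mathtools}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate,1]{label=\textit{(\roman*)}}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thmnn}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\RRmn}{{\mathbb{R}^{m\times n}}}
\newcommand{\son}{{\mathrm{SO}(n)}}
\newcommand{\Id}{\mathrm{Id}}
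\newcommand{\one}{\mathbf{1}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Gp}{\mathrm{G}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Step}[1]{\medskip\noindent\emph{Step #1.}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\diag}{diag}

\title[Quantitative rigidity of closed sets]{A characterization of closed subsets of $\RRmn$ satisfying $L^p$ rigidity estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K\subset\RRmn$ be an arbitrary closed set, $p\in(1,\infty)$ and $Q:=(0,1)^n$. We show that the estimate
\[
\norm{Du-(Du)_Q}_{L^p}\le C\norm{\dist_K(Du)}_{L^p}\qquad\forall u\in W^{1,p}(Q;\RR^m)
\]
holds \emph{if and only if} every blow-up of $K$ is rigid for sequences bounded in weak $L^p$. This removes both the manifold structure and the compactness from a recent theorem of Borken. The admissible exponents always form an open half-line $(p_K,\infty)$, and the estimate is stable under small Lipschitz perturbations of $K$. Every value $p_K\in(1,\infty)$ is attained by a union of two or three segments, and weak $L^p$ cannot be replaced by $L^p$. In $\RR^{3\times3}$ there is a compact set all of whose blow-ups are rigid for bounded sequences, but which satisfies the estimate for no $p$.
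\end{abstract}
\maketitle

\section{Introduction}

By a theorem of Liouville, a smooth map on a connected domain whose gradient is everywhere a rotation is a rigid motion. \textsc{Reshetnyak} \cite{Res} extended this to sequences of approximate solutions. The optimal quantitative form is due to \textsc{Friesecke, James and M\"uller} \cite{FJM}: the $L^2$ distance of a gradient from a single rotation is bounded by a constant times its $L^2$ distance from $\son$. We study which sets of matrices share this property with $\son$. Our terminology follows \cite{Bor}, except that we also need unbounded sequences.

\begin{definition}
Let $K\subset\RRmn$ be closed and nonempty, $p\in(1,\infty)$ and $Q:=(0,1)^n$.
\begin{enumerate}
\item $K$ is \emph{exactly rigid} if all $u\in W^{1,\infty}(Q;\RR^m)$ with $Du\in K$ a.e.\ are affine.
\item Let $X$ be one of the spaces $L^\infty\subset\exp L\subset L^p\subset L^{p,\infty}$ over $Q$. Then $K$ is \emph{sequentially rigid in $X$} if the following holds. Whenever $u_j\in W^{1,1}(Q;\RR^m)$, the sequence $(Du_j)$ is bounded in $X$, and $\dist_K(Du_j)\to0$ in measure, a subsequence of $(Du_j)$ converges in measure to a constant matrix. If $X$ is not mentioned, we mean $X=L^\infty$.
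\item $K$ satisfies \emph{$L^p$ quantitative rigidity} if, for some $C<\infty$,
\begin{equation}\label{eq:QR}
\norm{Du-(Du)_Q}_{L^p}\le C\norm{\dist_K(Du)}_{L^p}\qquad\forall u\in W^{1,p}(Q;\RR^m).
\end{equation}
Here $(Du)_Q$ is the mean of $Du$. The least such $C$ is denoted by $C_{QR}(K,p)$.
\end{enumerate}
\end{definition}

Boundedness in $L^{p,\infty}$ means that $\abs{\{\abs{Du_j}>t\}}\le Ct^{-p}$ for all $j$ and all $t>0$. Boundedness in $\exp L$ means the same with $Ce^{-t/C}$ on the right.

The estimate \eqref{eq:QR} was established for incompatible wells by \textsc{Chaudhuri and M\"uller} \cite{CM} and \textsc{De Lellis and Sz\'ekelyhidi} \cite{DS}. \textsc{Lamy, Lorent and Peng} \cite{LLP} proved its interior version for $p=2$ and smooth closed curves $K\subset\RR^{2\times2}$ with
\begin{equation}\label{eq:LLP}
\abs{A-B}^2\le C\abs{\det(A-B)}\qquad\forall A,B\in K.
\end{equation}
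These results are contained in the following theorem, which is the most general one known to us and the starting point of this paper.

\begin{thmnn}[{\textsc{Borken} \cite[Thm.~1.2]{Bor}}]
A compact $C^1$-submanifold with boundary $K\subset\RRmn$ satisfies $L^p$ quantitative rigidity, $p\in(1,\infty)$, if and only if
\begin{enumerate}[label=\textit{(\alph*)}]
\item $K$ is sequentially rigid, and
\item every tangent space $T_AK$ is exactly rigid.
\end{enumerate}
\end{thmnn}

In particular, the exponent plays no role for such sets. The proof linearizes $\dist_K$ and uses a Korn inequality on $T_AK$. It therefore does not cover corners, junctions, general fractal sets or unbounded sets. We ask: \emph{which closed sets satisfy \eqref{eq:QR}, and for which $p$?} Tangent spaces will be replaced by the following objects, a variant of the microsets of \textsc{Furstenberg} \cite{Fur}.

\begin{definition}
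A closed set $T$ is a \emph{blow-up} of $K$ if there are $A_j\in K$ and $r_j>0$ such that the distance functions of the sets $(K-A_j)/r_j$ converge to $\dist_T$ locally uniformly. If one can choose $r_j\to0$, then $T$ is a \emph{tangent set} of $K$.
\end{definition}

Note that the base points may move. For a compact $C^1$-submanifold with boundary, every tangent space is a tangent set, and every tangent set lies in a tangent space. One might thus expect \eqref{eq:QR} to hold exactly when all blow-ups are sequentially rigid. This turns out to be false, and one has to test with a class of unbounded sequences that depends on $p$.

\subsection{Main results}
Our first theorem answers the question in all dimensions and for each exponent.

\begin{theorem}\label{thm:main}
Let $K\subset\RRmn$ be closed and nonempty.
\begin{enumerate}
\item Let $p\in(1,\infty)$. Then $K$ satisfies $L^p$ quantitative rigidity if and only if every blow-up of $K$ is sequentially rigid in $L^{p,\infty}$.
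\item $K$ satisfies $L^p$ quantitative rigidity for some $p\in(1,\infty)$ if and only if every blow-up of $K$ is sequentially rigid in $\exp L$.
\end{enumerate}
If $K$ is compact, it is equivalent in both cases to require (a) and to impose the stated condition on the tangent sets only.
\end{theorem}

The second theorem says that \eqref{eq:QR} is an open condition in both $p$ and $K$. For compact $C^1$-submanifolds, the stability statement is \cite[Thm.~1.3]{Bor}; a qualitative predecessor for $\son$ is due to \textsc{Zhang} \cite{Zha}.

\begin{theorem}\label{thm:stab}
For every nonempty closed $K\subset\RRmn$ there is $p_K\in[1,\infty]$ such that $L^p$ quantitative rigidity holds exactly for $p\in(p_K,\infty)$. For each such $p$ there are $\rho(K,p)>0$ and $C(K,p)<\infty$ such that
\[
C_{QR}(\Phi(K),p)\le C\qquad\text{for all }\Phi:K\to\RRmn\text{ with }\Lip(\Phi-\mathrm{id})\le\rho .
\]
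\end{theorem}

For sets that are flat at small scales, the criterion reduces to a condition on exact solutions.

\begin{corollary}\label{cor:flat}
Let $K\subset\RRmn$ be compact, and suppose that each tangent set of $K$ lies in a linear subspace without rank-one matrices. If $K$ is sequentially rigid and all its tangent sets are exactly rigid, then $p_K=1$. Otherwise $p_K=\infty$.
\end{corollary}

An exactly rigid subspace contains no rank-one matrices, so Theorem~\ref{thm:main} and Corollary~\ref{cor:flat} contain Borken's theorem. They also show, for instance, that for compact $E\subset(0,\infty)$ the set $E\cdot\son$ satisfies \eqref{eq:QR} if and only if $E$ is porous (Example~\ref{ex:porous}).

Without flatness, every threshold occurs.

\begin{theorem}\label{thm:ex}
\leavevmode
\begin{enumerate}
\item Let $q\in(1,\infty)$. Put $n=2$ if $q<2$ and $n=3$ if $q\ge2$, and let
\[
S_q:=\bigcup_{i=1}^n\Bigl\{t\Bigl(\Id-\frac nq\,e_i\otimes e_i\Bigr):0\le t\le1\Bigr\}\subset\RR^{n\times n}.
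\]
Then every blow-up of $S_q$ is sequentially rigid in $L^q$, and $p_{S_q}=q$.
\item In $\RR^{3\times3}$, all blow-ups of the two sets
\[
S_\infty:=\bigcup_{i=1}^3\{t\,\Id-t^2e_i\otimes e_i:0\le t\le1\},\qquad
\Pi:=\bigcup_{i=1}^3\{t\,\Id-e_i\otimes e_i:t\in\RR\}
\]
are sequentially rigid, but $p_{S_\infty}=p_\Pi=\infty$.
\end{enumerate}
\end{theorem}

Hence in Theorem~\ref{thm:main} one cannot replace $L^{p,\infty}$ by $L^p$, for any $p$, nor $\exp L$ by $L^\infty$. The three parallel lines $\Pi$ form a smooth submanifold satisfying (a) and (b), so these two conditions are insufficient without compactness. For piecewise affine submanifolds, see Remark~\ref{rem:Lip}.

The proof of Theorem~\ref{thm:main} does not linearize. By compactness we show that, where $Du$ is close to $K$ relative to its mean oscillation, the oscillation must grow at a definite rate on subcubes. A stopping time argument turns this into \eqref{eq:QR}.

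Several of the tools have a long history. The use of the sharp maximal function of \textsc{Fefferman and Stein} \cite{FS} in nonlinear $L^p$ estimates goes back to \textsc{Iwaniec} \cite{Iwa}, and sparse families of stopping cubes are familiar from the work of \textsc{Lerner} \cite{Ler}. Our proof of necessity adapts the truncation method for very weak solutions in \cite{Lew,DHM}. Dependence on the exponent, and self-improvement in it, were studied by \textsc{Yan and Zhou} \cite{YZ1,YZ2} for the related coercivity inequality for cones and compactly supported maps. The lower bounds in Theorem~\ref{thm:ex} use the staircase laminates of \textsc{Faraco} \cite{Far}, in a continuous form as in \cite{BSV}. For $q<2$, the laminate and its exponent are those known for isotropic elliptic equations in the plane \cite{Far,AFS}.

\subsection{Structure of the paper}
Section~\ref{sec:prelim} collects facts on truncation, blow-ups and maximal functions. Theorem~\ref{thm:main} and Corollary~\ref{cor:flat} are proved in Section~\ref{sec:main}, and Theorem~\ref{thm:stab} in Section~\ref{sec:stab}. Section~\ref{sec:ex} contains the examples, including the proof of Theorem~\ref{thm:ex}. We work on the cube throughout. By \cite[Prop.~A.1]{Bor}, which holds for all closed sets, \eqref{eq:QR} carries over to bounded John domains.

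\section{Preliminaries and Notation}\label{sec:prelim}

\subsection{General notation}
Closed sets of matrices are assumed to be nonempty. Constants may depend on $m$ and $n$ without mention. Each notion of rigidity above passes to closed subsets and is invariant under translations and dilations of $K$; the latter operations preserve $C_{QR}$. If $(f_j)$ is bounded in $L^{p,\infty}(Q)$ and $q<p$, then $(\abs{f_j}^q)$ is equi-integrable.

\subsection{Truncation and blow-ups}
We use Lipschitz truncation in the following form.

\begin{lemma}[{\cite[Prop.~A.1]{FJM}}]\label{lem:trunc}
There is $C_0\ge1$ such that for all $u\in W^{1,1}(Q;\RR^m)$ and $\lambda>0$ there exists $v\in W^{1,\infty}(Q;\RR^m)$ with
\[
\norm{Dv}_{L^\infty}\le C_0\lambda,\qquad \abs{\{Du\ne Dv\}}\le\frac{C_0}{\lambda}\int_{\{\abs{Du}>\lambda\}}\abs{Du}\dd x .
\]
\end{lemma}

\begin{lemma}\label{lem:blow}
Let $K\subset\RRmn$ be closed and $p\in(1,\infty)$.
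\begin{enumerate}
\item For any $A_j\in K$ and $r_j>0$, a subsequence of $K_j:=(K-A_j)/r_j$ converges to a blow-up. Every blow-up contains $0$.
\item If $K$ satisfies $L^p$ quantitative rigidity, then so does every blow-up of $K$.
\item If $K$ is compact, then $K$ is sequentially rigid if and only if it is sequentially rigid in $L^{p,\infty}$. Moreover, every blow-up is a tangent set, is $\{0\}$, or has the form $(K-A)/r$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The functions $\dist_{K_j}$ are $1$-Lipschitz and vanish at $0$, so a subsequence converges locally uniformly to some $g$. With $T:=g^{-1}(0)$ we have $g\le\dist_T$. Equality holds because, for fixed $F$, the points of $K_j$ nearest to $F$ are bounded and accumulate in $T$.

(ii) For Lipschitz $u$, pass to the limit in the estimate for $K_j$. Then use density.

(iii) Let $\lambda>\max_{A\in K}\abs A$. If $(Du_j)$ is bounded in $L^{p,\infty}$ and $\dist_K(Du_j)\to0$ in measure, then $\int_{\{\abs{Du_j}>\lambda\}}\abs{Du_j}\to0$ by equi-integrability. By Lemma~\ref{lem:trunc}, $Du_j$ agrees with a bounded sequence of gradients outside sets of vanishing measure. This proves the first claim. The three alternatives correspond to $r_j\to0$, $r_j\to\infty$ and $r_j\to r\in(0,\infty)$ along a subsequence.
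\end{proof}

\subsection{Dyadic maximal functions}
In Sections~\ref{sec:prelim} and~\ref{sec:main}, the letters $R,R'$ denote dyadic subcubes of $Q$, including $Q$ itself. We ignore their boundaries. For $f\in L^1(Q)$, possibly matrix-valued, set
\[
\omega(f,R):=\fint_R\abs{f-(f)_R}\dd x,\qquad Mf(x):=\sup_{R\ni x}\fint_R\abs f,\qquad f^\#(x):=\sup_{R\ni x}\omega(f,R).
\]
Recall that $\abs f\le Mf$ a.e., that $\abs{\{Mf>t\}}\le\norm f_{L^1}/t$, and that $M$ is bounded on $L^q$ for $q>1$. The next lemma is classical \cite{FS}; we include the proof for the precise form of (iii).

\begin{lemma}\label{lem:dyadic}
Let $(f)_Q=0$ and $s:=\norm f_{L^1}>0$. Then:
\begin{enumerate}
\item $\abs{\{f^\#>t\}}\le2s/t$ for $t>0$;
\item $\int_{\{\abs f>t\}}\abs f\dd x\le2^nt\,\abs{\{Mf>t\}}$ for $t\ge s$;
\item $\abs{\{Mf>t+h\}}\le\frac{2^na}{h}\abs{\{Mf>t\}}+\abs{\{f^\#>a\}}$ for $h>0$ and $0<a\le t$;
\item $\norm f_{L^q}\le C(q)\norm{f^\#}_{L^q}$ if $f\in L^q$ and $1<q<\infty$.
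\end{enumerate}
\end{lemma}

\begin{proof}
Item (i) follows from $f^\#\le2Mf$. For $t\ge s$, the set $\{Mf>t\}$ is the disjoint union of the maximal cubes $R$ with $\fint_R\abs f>t$. Each has a dyadic parent $\hat R$, and $\fint_{\hat R}\abs f\le t$. This gives (ii).

If such a cube $R$ is not contained in $\{f^\#>a\}$, then $g:=(f-(f)_{\hat R})\chi_R$ satisfies $\norm g_{L^1}\le2^na\abs R$. By maximality, $R\cap\{Mf>t+h\}\subset\{Mg>h\}$, and the latter set has measure at most $2^na\abs R/h$. Summing over $R$ proves (iii) for $t\ge s$. For $t<s$ it is trivial, since $f^\#\ge s>a$ everywhere.

Finally, take $h=t$ and $a=\theta t$ in (iii), multiply by $qt^{q-1}$ and integrate. This yields $2^{-q}\norm{Mf}_{L^q}^q\le2^n\theta\norm{Mf}_{L^q}^q+\theta^{-q}\norm{f^\#}_{L^q}^q$, and (iv) follows for small $\theta$.
\end{proof}

\section{Proof of Theorem~\ref*{thm:main}}\label{sec:main}

The last sentence of the theorem follows from parts (i) and (ii) by Lemma~\ref{lem:blow}(iii). It remains to prove these two parts.

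\subsection{Proof of Necessity}
Since $\exp L\subset L^{p,\infty}$, necessity in both parts follows from Lemma~\ref{lem:blow}(ii) and the next lemma. Its point is that the sequences need not be bounded in $L^p$.

\begin{lemma}\label{lem:nec}
A closed set $T$ satisfying $L^p$ quantitative rigidity is sequentially rigid in $L^{p,\infty}$.
\end{lemma}

\begin{proof}
We may assume $0\in T$. Let $(Du_j)$ be bounded in $L^{p,\infty}$ with $\dist_T(Du_j)\to0$ in measure. Along a subsequence, the laws of $Du_j$ converge narrowly to a probability measure $\nu$ with $\sup_tt^p\nu(\{\abs F>t\})<\infty$. Hence
\[
\tau(\lambda):=\lambda^{p-1}\int_{\{\abs F\ge\lambda\}}\abs F\dd\nu(F)
\]
is a bounded function of $\lambda>0$. We must show that $\nu$ is a Dirac mass. Below, $C=C(T,p)$.

Fix $\lambda$, let $v_j$ be the truncation of $u_j$ from Lemma~\ref{lem:trunc}, and put $E_j:=\{Du_j\ne Dv_j\}$. The function $\abs F\chi_{\{\abs F\ge\lambda\}}$ is upper semicontinuous and $(Du_j)$ is equi-integrable, so
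\[
\limsup_{j\to\infty}\lambda^p\abs{E_j}\le C_0\tau(\lambda).
\]
The function $\dist_T(Dv_j)$ is bounded by $C_0\lambda$ and equals $\dist_T(Du_j)$ outside $E_j$. By \eqref{eq:QR} and bounded convergence,
\[
\limsup_{j\to\infty}\int_Q\int_Q\abs{Dv_j(x)-Dv_j(y)}^p\dd x\dd y\le C\limsup_{j\to\infty}\int_Q\dist_T^p(Dv_j)\dd x\le C\tau(\lambda).
\]
Replacing $Dv_j$ by $Du_j$, we obtain for every $h>0$
\[
\iint\min\{\abs{F-G},h\}^p\dd\nu(F)\dd\nu(G)\le C(1+h^p\lambda^{-p})\tau(\lambda).
\]
Letting first $\lambda\to\infty$ and then $h\to\infty$ gives
\begin{equation}\label{eq:twice}
\iint\abs{F-G}^p\dd\nu(F)\dd\nu(G)\le C\liminf_{\lambda\to\infty}\tau(\lambda).
\end{equation}
The right-hand side is finite, so $\nu$ has a finite $p$-th moment. But then $\tau(\lambda)\le\int_{\{\abs F\ge\lambda\}}\abs F^p\dd\nu\to0$, and \eqref{eq:twice} shows that $\nu$ is a Dirac mass.
\end{proof}

\subsection{Proof of Sufficiency}
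We pass through a property that involves only a bounded range of levels of $(Du)^\#$.

\begin{definition}
Let $p\in(1,\infty)$, $N\ge4$ and $\eta\in(0,1]$. A closed set $K$ has the \emph{growth property} $\Gp(p,N,\eta)$ if, for every $u\in W^{1,1}(Q;\RR^m)$ with
\[
s:=\omega(Du,Q)>0\qquad\text{and}\qquad\int_Q\dist_K(Du)\dd x\le\eta s,
\]
there exists $t\in[4,N]$ such that
\begin{equation}\label{eq:growth}
t^p\,\abs{\{(Du)^\#>ts\}}\ge4 .
\end{equation}
\end{definition}

The level $t$ may depend on $u$. This freedom is what produces the space $L^{p,\infty}$. Sufficiency in both parts of Theorem~\ref{thm:main} follows by combining the next two propositions, the second with $q=p$.

\begin{proposition}\label{prop:compact}
Let $K\subset\RRmn$ be closed.
\begin{enumerate}
\item If all blow-ups of $K$ are sequentially rigid in $L^{p,\infty}$, then $\Gp(p,N,\eta)$ holds for some $N$ and $\eta$.
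\item If all blow-ups of $K$ are sequentially rigid in $\exp L$, then $\Gp(p,4,\eta)$ holds for some $p$ and $\eta$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop:tree}
Suppose that $K$ has the property $\Gp(p,N,\eta)$. Then
\[
C_{QR}(K,q)\le C(q)\,N/\eta\qquad\text{for all }q\in(1,\infty)\text{ with }N^{p-q}\le2 .
\]
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:compact}]
Suppose that the conclusion fails. For $j\ge4$, choose a map $u_j$ violating $\Gp(p,j,1/j)$ in case (i), and violating $\Gp(j+1,4,1/j)$ in case (ii). Set
\[
s_j:=\omega(Du_j,Q),\qquad f_j:=\bigl(Du_j-(Du_j)_Q\bigr)/s_j .
\]
Then $f_j$ is a gradient with $(f_j)_Q=0$ and $\norm{f_j}_{L^1}=1$. All constants below are independent of $j$.

\Step{1} We claim that
\begin{equation}\label{eq:tail}
\abs{\{Mf_j>t\}}\le\psi(t)\qquad\text{for }0<t\le j,
\end{equation}
where $\psi(t)=Ct^{-p}$ in case (i) and $\psi(t)=Ce^{-t/C}$ in case (ii).

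In case (i), the failure of \eqref{eq:growth} gives $\abs{\{f_j^\#>a\}}\le(4/a)^p$ for $4\le a\le j$, and this bound is trivial for $a<4$. Apply Lemma~\ref{lem:dyadic}(iii) with $h=t$ and $a=\theta t$, where $\theta:=2^{-n-p-1}$. For $2t\le j$ we get
\[
(2t)^p\abs{\{Mf_j>2t\}}\le\tfrac12t^p\abs{\{Mf_j>t\}}+(8/\theta)^p .
\]
Thus the finite number $\sup_{0<t\le j}t^p\abs{\{Mf_j>t\}}$ is at most $2(8/\theta)^p$.

In case (ii) we have $\abs{\{f_j^\#>4\}}\le4^{-j}$. Iterating Lemma~\ref{lem:dyadic}(iii) with $a=4$ and $h=2^{n+3}$ gives
\[
\abs{\{Mf_j>4+kh\}}\le2^{-k}+2\cdot4^{-j}\le3\cdot2^{-k},\qquad k=0,\dots,j,
\]
which implies \eqref{eq:tail}.

\Step{2} Apply Lemma~\ref{lem:trunc} with $\lambda=j$ to a potential of $f_j$. Call the result $v_j$, and put $E_j:=\{Dv_j\ne f_j\}$. By Lemma~\ref{lem:dyadic}(ii) and \eqref{eq:tail},
\[
\int_{\{\abs{f_j}>j\}}\abs{f_j}\dd x\le2^nj\psi(j),\qquad\abs{E_j}\le C\psi(j).
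\]
It follows that
\begin{equation}\label{eq:close}
\norm{Dv_j-f_j}_{L^1}\le(C_0+1)j\abs{E_j}+\int_{\{\abs{f_j}>j\}}\abs{f_j}\dd x\le Cj\psi(j)\to0 .
\end{equation}
The set $\{\abs{Dv_j}>t\}$ is null for $t>C_0j$. For $t\le C_0j$, its measure is at most $\psi(t/C_0)+\abs{E_j}\le C\psi(t/C_0)$. Hence $(Dv_j)$ is bounded in $L^{p,\infty}$ in case (i), and in $\exp L$ in case (ii).

\Step{3} Let $A_j\in K$ be nearest to $(Du_j)_Q$. Put $K_j:=(K-A_j)/s_j$ and $B_j:=((Du_j)_Q-A_j)/s_j$. Then
\[
\int_Q\dist_{K_j}(B_j+f_j)\dd x\le\frac1j,\qquad\abs{B_j}=\dist_{K_j}(B_j)\le1+\frac1j .
\]
Along a subsequence, $B_j\to B$ and $K_j$ converges to a blow-up $T$. Since $\abs{\{\abs{f_j}>t\}}\le1/t$, the locally uniform convergence of the distance functions and \eqref{eq:close} give $\dist_T(B+Dv_j)\to0$ in measure.

By the hypothesis on $T$, a subsequence of $(Dv_j)$ converges to a constant in measure, and hence in $L^1$ by equi-integrability. By \eqref{eq:close} the same holds for $(f_j)$. This contradicts $(f_j)_Q=0$ and $\norm{f_j}_{L^1}=1$.
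\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tree}]
Let $u\in W^{1,q}(Q;\RR^m)$, and write $\omega(R):=\omega(Du,R)$ and $d:=\dist_K(Du)$. We may assume $\omega(Q)>0$.

\Step{1} We construct a family of stopping cubes. A cube $R$ with $\omega(R)>0$ is called \emph{good} if $\fint_Rd\le\eta\,\omega(R)$, and \emph{bad} otherwise. For a good cube $R=x_0+rQ$, let $t_R\in[4,N]$ be a level given by the growth property for the map $r^{-1}u(x_0+r\,\cdot)$. For a bad cube, let $t_R:=4$. The \emph{successors} of $R$ are the maximal dyadic cubes $R'\subset R$ with
\[
\omega(R')>t_R\,\omega(R).
\]
Let $E_R$ be the part of $R$ not covered by its successors. Lemma~\ref{lem:dyadic}(i), rescaled to $R$, gives
\begin{equation}\label{eq:sparse}
\abs{E_R}\ge\tfrac12\abs R .
\end{equation}
If $R$ is good, then \eqref{eq:growth} and the assumption on $q$ give
\begin{equation}\label{eq:double}
\sum_{R'\text{ successor of }R}\abs{R'}\,\omega(R')^q\ge4t_R^{\,q-p}\abs R\,\omega(R)^q\ge2\abs R\,\omega(R)^q .
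\end{equation}
Let $\cS$ consist of $Q$, its successors, their successors, and so on. By \eqref{eq:sparse}, the $k$-th generation has total measure at most $2^{-k}$. Hence the sets $E_R$, $R\in\cS$, partition $Q$ up to a null set.

\Step{2} We claim that
\begin{equation}\label{eq:sharp}
\omega(R)\le(Du)^\#\le N\omega(R)\qquad\text{on }E_R,\quad R\in\cS .
\end{equation}
The lower bound is clear. A dyadic cube $R'\subset R$ meeting $E_R$ satisfies $\omega(R')\le t_R\,\omega(R)$. A dyadic cube $R'\supset R$ satisfies $\omega(R')\le\omega(R)$, by maximality of the successors and induction on the generation of $R$. This proves \eqref{eq:sharp}.

Set $\Sigma:=\sum_{R\in\cS}\abs R\,\omega(R)^q$. From \eqref{eq:sparse} and \eqref{eq:sharp},
\begin{equation}\label{eq:Sigma}
N^{-q}\norm{(Du)^\#}_{L^q}^q\le\Sigma\le2\norm{(Du)^\#}_{L^q}^q<\infty .
\end{equation}

\Step{3} Each cube of $\cS$ is a successor of at most one cube of $\cS$. Summing \eqref{eq:double} therefore shows that the good cubes contribute at most $\Sigma/2$ to $\Sigma$. As $\Sigma$ is finite, the bad cubes contribute at least $\Sigma/2$. On a bad cube $R$ we have $\omega(R)\le\eta^{-1}Md$, so by \eqref{eq:sparse}
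\[
\Sigma\le2\sum_{R\in\cS\text{ bad}}\abs R\,\omega(R)^q\le\frac4{\eta^q}\sum_{R\in\cS}\int_{E_R}(Md)^q\dd x\le\frac{C(q)}{\eta^q}\norm d_{L^q}^q .
\]
We conclude by \eqref{eq:Sigma} and Lemma~\ref{lem:dyadic}(iv), applied to $Du-(Du)_Q$.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}. We now deduce the flat case.

\begin{proof}[Proof of Corollary~\ref{cor:flat}]
Sequential rigidity implies exact rigidity. By Theorem~\ref{thm:main}, it thus suffices to show the following: an exactly rigid closed subset $T$ of a subspace $V$ without rank-one matrices is sequentially rigid in $L^{p,\infty}$ for every $p>1$.

Let $\pi$ be the orthogonal projection onto $V^\perp$ and fix $q\in(1,p)$. The operator $u\mapsto\pi Du$ has injective symbol. Hence its kernel consists of smooth maps, and Mikhlin's theorem gives $\norm{D\phi}_{L^q}\le C\norm{\pi D\phi}_{L^q}$ for compactly supported $\phi\in W^{1,q}$.

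Let $(Du_j)$ be bounded in $L^{p,\infty}$ with $\dist_T(Du_j)\to0$ in measure. Then $\pi Du_j\to0$ in $L^q$. After subtracting constants and passing to a subsequence, $u_j\to u$ in $L^q$. Taking $\phi=\chi\,(u_j-u_k)$ with $\chi\in C_c^\infty(Q)$, we find that $Du_j\to Du$ in $L^q_{\mathrm{loc}}$. So $Du\in T$ and $u$ is smooth. By exact rigidity, $u$ is affine on every compact subcube of $Q$, and hence on $Q$.
\end{proof}

\section{Proof of Theorem~\ref*{thm:stab}}\label{sec:stab}

The growth property is stable under perturbations of the set.

\begin{lemma}\label{lem:perturb}
Let $K$ have the property $\Gp(p,N,\eta)$, and let $\Phi:K\to\RRmn$ satisfy $\Lip(\Phi-\mathrm{id})\le\rho:=\eta/20$. Then $\tilde K:=\Phi(K)$ is closed and has the property $\Gp(p,N,\eta/2)$.
\end{lemma}

\begin{proof}
The map $\Phi$ is bi-Lipschitz, so $\tilde K$ is closed. Let $s=\omega(Du,Q)>0$ and $\int_Q\dist_{\tilde K}(Du)\le\eta s/2$. Choose $A\in K$ with $\Phi(A)$ nearest to $(Du)_Q$. Then $\abs{(Du)_Q-\Phi(A)}\le3s/2$, and so $\norm{Du-\Phi(A)}_{L^1}\le5s/2$.

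Given a matrix $F$, choose $B\in K$ with $\Phi(B)$ nearest to $F$. Then $\abs{B-A}\le2\abs{\Phi(B)-\Phi(A)}\le4\abs{F-\Phi(A)}$, whence
\[
\dist_K(F+A-\Phi(A))\le\abs{F-\Phi(B)}+\rho\abs{B-A}\le\dist_{\tilde K}(F)+4\rho\abs{F-\Phi(A)} .
\]
The map $v(x):=u(x)+(A-\Phi(A))x$ therefore satisfies $\int_Q\dist_K(Dv)\le\eta s/2+10\rho s=\eta s$. Since $Dv-Du$ is constant, \eqref{eq:growth} for $v$ is the same as \eqref{eq:growth} for $u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
If no exponent is admissible, put $p_K=\infty$. Otherwise let $K$ satisfy $L^p$ quantitative rigidity. By Theorem~\ref{thm:main} and Proposition~\ref{prop:compact}, it has the property $\Gp(p,N,\eta)$ for some $N$ and $\eta$. By Proposition~\ref{prop:tree}, every $q>1$ with $q\ge p-\log2/\log N$ is admissible. Hence the admissible exponents form an open half-line. Lemma~\ref{lem:perturb} and Proposition~\ref{prop:tree} give $C_{QR}(\Phi(K),p)\le2C(p)N/\eta$ whenever $\Lip(\Phi-\mathrm{id})\le\eta/20$.
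\end{proof}

\section{Examples}\label{sec:ex}

We start with an application of Corollary~\ref{cor:flat}. It complements the estimate of \textsc{Faraco and Zhong} \cite{FZ} for conformal matrices, in which $Du$ is compared with gradients of M\"obius maps rather than with constants.

\begin{example}[Infinitely many wells]\label{ex:porous}
Let $n\ge2$, let $E\subset(0,\infty)$ be compact, and let $K:=E\cdot\son$. Call $E$ \emph{porous} if, for some $c>0$, every bounded interval $I$ contains an open interval of length $c\abs I$ that misses $E$. We claim that $p_K=1$ if $E$ is porous, and $p_K=\infty$ otherwise.

Near $\lambda O\in K$, where $O\in\son$, use the coordinates $(t,W)\mapsto(\lambda+t)O\exp(W/\lambda)$ with $W$ skew-symmetric. They show that the tangent sets of $K$ are exactly the sets
\[
O\bigl(E'\,\Id+\RR^{n\times n}_{\mathrm{skew}}\bigr),\qquad O\in\son,\quad E'\text{ a tangent set of }E .
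\]
The subspace $V:=\RR\,\Id+\RR^{n\times n}_{\mathrm{skew}}$ contains no rank-one matrices, so Corollary~\ref{cor:flat} applies.

If $E$ is porous, then so is each $E'$, and none of these sets contains an interval. A solution of $Du\in E'\,\Id+\RR^{n\times n}_{\mathrm{skew}}$ is smooth. Its symmetric gradient is therefore constant, and $u$ is affine. Moreover, every bounded sequence of gradients approaching $K$ in measure has a subsequence converging in measure to the gradient of a smooth conformal map $u$ (see \cite{Res} and \cite[Sect.~5]{Bor}). The conformal factor of $u$ takes values in $E$ and so is constant. By Liouville's theorem $u$ is affine. Thus $p_K=1$.

If $E$ is not porous, there are intervals $I_j$ of bounded length in which $E$ is $\abs{I_j}/j$-dense. Rescaling by $r_j=\abs{I_j}/\sqrt j$ near their midpoints gives the tangent set $E'=\RR$. The map $x\mapsto\abs x^2e_1-2x_1x$ shows that $V$ is not exactly rigid, so $p_K=\infty$.
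\end{example}

The rest of this section proves Theorem~\ref{thm:ex}. Let $n\in\{2,3\}$. We identify diagonal matrices with points $\xi\in\RR^n$, so that $\Id$ becomes $\one=(1,\dots,1)$ and $e_i\otimes e_i$ becomes $e_i$. All sets in the theorem have the form
\begin{equation}\label{eq:form}
K=\{B_i(t):t\in J,\ 1\le i\le n\},\qquad B_i(t):=t\one-\sigma(t)e_i,
\end{equation}
where $J$ is a closed interval and $\sigma\ge0$ is smooth. A staircase laminate gives the lower bounds on $p_K$.

\begin{lemma}\label{lem:stair}
Let $K$ be as in \eqref{eq:form} and satisfy $L^p$ quantitative rigidity. Suppose that $\sigma>0$ on $[a,b]\subset J$, and let $w>0$ solve $w'=-nw/\sigma$ there. Then
\begin{equation}\label{eq:stair}
n\int_a^b(t-a)^p\,\frac{w(t)}{\sigma(t)}\dd t\le C_{QR}(K,p)^p\,w(b)\,\sigma(b)^p .
\end{equation}
\end{lemma}

\begin{proof}
Normalize $w(a)=1$, and let $\varepsilon=(b-a)/k$ with $k\in\mathbb N$. Start from the Dirac mass at $a\one$. For $t=a,a+\varepsilon,\dots,b-\varepsilon$ in turn, and for each such $t$ for $i=1,\dots,n$, split the mass at $X=t\one+\varepsilon(e_1+\dots+e_{i-1})$ according to
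\[
X=\frac{\sigma(t)}{\sigma(t)+\varepsilon}\,(X+\varepsilon e_i)+\frac{\varepsilon}{\sigma(t)+\varepsilon}\,\bigl(X-\sigma(t)e_i\bigr).
\]
The first point is split in the next step. The second is left in place, and lies within $n\varepsilon$ of $B_i(t)$. The result is a laminate $\nu_k$ of finite order with barycenter $a\one$. Such a measure is the limit of the laws of a bounded sequence of gradients on $Q$ \cite[Lem.~3.2]{MS}. Hence \eqref{eq:QR} gives
\[
\int\abs{\xi-a\one}^p\dd\nu_k\le C_{QR}(K,p)^p\int\dist_K^p\dd\nu_k .
\]
In passing from $t\one$ to $(t+\varepsilon)\one$, the moving mass is multiplied by $(1+\varepsilon/\sigma(t))^{-n}$. So the measures $\nu_k$, whose supports are uniformly bounded, converge to
\[
w(b)\,\delta_{b\one}+\sum_{i=1}^n\int_a^b\frac{w(t)}{\sigma(t)}\,\delta_{B_i(t)}\dd t .
\]
It remains to note that $\abs{B_i(t)-a\one}\ge t-a$ and $\dist_K(b\one)\le\sigma(b)$.
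\end{proof}

For the upper bounds we use \emph{separately convex} functions, that is, functions convex on all segments parallel to the axes. We rely on the following theorem of \textsc{Lee, M\"uller and M\"uller}.

\begin{thmnn}[{\cite[Thm.~1.5]{LMM}}]
Let $q\in(1,\infty)$, and let $f:\RR^n\to\RR$ be separately convex with $0\le f\le C(1+\abs\cdot^q)$. Suppose that $v_j\rightharpoonup v$ in $L^q(\RR^n;\RR^n)$ and that $(\partial_kv_j^i)_j$ is precompact in $W^{-1,q}(\RR^n)$ for all $k\ne i$. Then $\int f(v)\phi\le\liminf_j\int f(v_j)\phi$ for every nonnegative $\phi\in C_c(\RR^n)$.
\end{thmnn}

We also use a standard gluing construction, cf.\ \cite{MS}. Let $H\ge0$ be separately convex on $\RR^n$, let $U$ be open, and let $\varphi\in C(\overline U)$ be separately convex in $U$. Define
\[
[\varphi,H]_U:=\max\{\varphi,H\}\ \text{ in }U,\qquad[\varphi,H]_U:=H\ \text{ in }\RR^n\setminus U .
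\]
This function is separately convex near every point, except possibly the points of $\partial U$ where $\varphi\ge H$. If $U$ is bounded and $\varphi<0$ on $\partial U\cap H^{-1}(0)$, there are no such points once $H$ is replaced by a large multiple.

\begin{lemma}\label{lem:diag}
Let $q\in(1,\infty)$, and let $S\subset\RR^n$ be a closed set of diagonal matrices such that
\begin{enumerate}
\item $S=\Psi^{-1}(0)$ for a separately convex $\Psi$ with $0\le\Psi\le C(1+\abs\cdot^q)$;
\item no two points of $S$ differ in exactly one coordinate;
\item for each $A\in S$ there is a separately affine function $h$ such that $h|_S$ has a strict local maximum at $A$.
\end{enumerate}
Then $S$ is sequentially rigid in $L^q$.
\end{lemma}

\begin{proof}
Let $(Du_j)$ be bounded in $L^q$ with $\dist_S(Du_j)\to0$ in measure. By the decomposition lemma \cite[Lem.~1.2]{FMP}, we can pass to a subsequence and modify $u_j$ on sets of vanishing measure so that $(\abs{Du_j}^q)$ is equi-integrable. The off-diagonal entries of $Du_j$ then tend to $0$ in $L^q$. Let $v_j$ be the diagonal of $Du_j$. We may assume that $v_j\rightharpoonup v=Du$ in $L^q$, and that the laws of $v_j$ converge to a probability measure $\nu$ on $S$.

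For $k\ne i$ we have $\partial_kv_j^i=\partial_i\partial_ku_j^i\to0$ in $W^{-1,q}(Q)$. Thus the theorem above applies to $\chi v_j$ for every $\chi\in C_c^\infty(Q)$. Exhausting $Q$ and using equi-integrability, we obtain
\begin{equation}\label{eq:Jensen}
\int_Qf(v)\dd x\le\int f\dd\nu
\end{equation}
for all $f$ as in that theorem. The choice $f=\Psi$ gives $v\in S$ a.e. Since $Du$ is diagonal, $v^i$ depends only on $x_i$, so the essential range of $v$ is a product set. By (ii) it is a single point $A$.

Take $h$ as in (iii), and a ball $U$ around $A$ such that $h<h(A)$ on $S\cap\overline U\setminus\{A\}$. After adding a constant, $h(A)>0$ and $h<0$ on $S\cap\partial U$. For large $C$, the function $f:=[h,C\Psi]_U$ is admissible in \eqref{eq:Jensen}, and $f<f(A)$ on $S\setminus\{A\}$. Hence $\nu=\delta_A$, that is, $Du_j\to A$ in measure.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ex}]
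In part (i) put $\kappa:=n/q$. Then $0<\kappa<2$, and $\kappa>1$ if $n=2$. Let $\hat S_q$ be the cone generated by $S_q$, and let $\Pi_L:=\Pi\cap[-L,L]^3$ for $L\ge1$.

\Step{1} \emph{Failure of the estimates.} We apply Lemma~\ref{lem:stair} three times.

For $S_q$ take $\sigma=\kappa t$, $w=t^{-q}$ and $b=1$. Then \eqref{eq:stair} bounds $\int_a^1(t-a)^pt^{-q-1}\dd t$ uniformly as $a\to0$. This is impossible if $p\le q$.

For $S_\infty$ take $\sigma=t^2$, $w=e^{3/t}$ and $b=1$. The left-hand side of \eqref{eq:stair} diverges as $a\to0$, for every $p$.

For $\Pi$ take $\sigma=1$, $w=e^{-3t}$ and $a=0$. As $b\to\infty$, the right-hand side tends to $0$, while the left-hand side is positive and increasing.

Hence $p_{S_q}\ge q$ and $p_{S_\infty}=p_\Pi=\infty$. In Steps 2--5 we verify the hypotheses of Lemma~\ref{lem:diag} for $\hat S_q$, $\Pi_L$ and $S_\infty$.

\Step{2} \emph{A family of separately convex functions.} For $\xi\in\RR^n$ let $\mu:=\max_i\xi_i$. Let $y,z\ge0$ be the differences between $\mu$ and the remaining coordinates, with $z:=0$ if $n=2$. The functions $y+z=n\mu-\sum_i\xi_i$ and $yz$ are continuous, and the set \eqref{eq:form} is
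\begin{equation}\label{eq:form2}
\{\mu\in J,\ yz=0,\ y+z=\sigma(\mu)\}.
\end{equation}
For smooth $\alpha,\beta,\gamma$, with $\gamma=0$ if $n=2$, consider the symmetric function
\begin{equation}\label{eq:ansatz}
\varphi=\alpha(\mu)+\beta(\mu)(y+z)+\gamma(\mu)\,yz .
\end{equation}
It is affine in $\xi_1$ as long as $\xi_1\le\max_{i>1}\xi_i$. At $\xi_1=\max_{i>1}\xi_i$, the derivative $\partial_1\varphi$ jumps by
\begin{equation}\label{eq:jump}
\alpha'+n\beta+(\beta'+2\gamma)(y+z),
\end{equation}
where $y+z=0$ if $n=2$. For larger $\xi_1$,
\begin{equation}\label{eq:second}
\partial_1^2\varphi=\alpha''+2(n-1)\beta'+2\gamma+(\beta''+2\gamma')(y+z)+\gamma''yz .
\end{equation}
So $\varphi$ is separately convex in any open set where the jumps \eqref{eq:jump} and the expression \eqref{eq:second} are nonnegative. For $n=3$ this shows that $yz$ is separately convex on $\RR^3$, and that $y+z+yz-\mu^2$ is separately convex on $\{\mu<3/2\}$.

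From now on we take $\beta=-\alpha'/n$ in \eqref{eq:ansatz}. If $n=2$, the jump vanishes and \eqref{eq:second} equals $-\alpha'''y/2$. If $n=3$, put $g:=2\gamma-\alpha''/3$. Then $\varphi$ is separately convex where
\begin{equation}\label{eq:cond}
g\ge0\qquad\text{and}\qquad g+g'\cdot(y+z)+\gamma''yz\ge0 .
\end{equation}

\Step{3} \emph{The function $\Psi$ for $\hat S_q$.} Let $U:=\{y+z<2\mu\}$. On $\overline U\setminus\{0\}$ we have $\mu>0$ and $yz\le\mu^2$. Take $\alpha=\mu^q$, and if $n=3$ take $\gamma=q^2\mu^{q-2}$. Then
\[
\varphi=\mu^{q-1}\Bigl(\mu-\frac{y+z}\kappa\Bigr)+\gamma(\mu)\,yz
\]
is positively $q$-homogeneous. For $n=2$ it is a form of \textsc{Burkholder}'s function \cite{Bur}, and it is separately convex in $U$ because $\alpha'''\le0$ for $1<q<2$. For $n=3$ we have $q\ge2$ and $g=c\mu^{q-2}$ with $c=2q^2-q(q-1)/3\ge q^2$. Hence $g'\ge0$, and in $U$
\[
\gamma''yz=q^2(q-2)(q-3)\mu^{q-4}yz\ge-\tfrac14q^2\mu^{q-2}.
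\]
So \eqref{eq:cond} holds in $U$. Next, let
\[
H:=(yz)^{q/2}+(y+z-\kappa\mu)_+^q .
\]
The first term vanishes if $n=2$, and is separately convex if $n=3$ because $q\ge2$. The second is convex, since $y+z-\kappa\mu=(n-\kappa)\mu-\sum_i\xi_i$. As $\kappa<2$, we have $H^{-1}(0)\subset U\cup\{0\}$. By homogeneity, $\varphi<CH$ on $\partial U\setminus\{0\}$ for large $C$.

The function $\Psi:=[\varphi,CH]_U$ is therefore convex on all axis-parallel lines that miss the origin. It is nonnegative and positively $q$-homogeneous, hence also convex on the axes. Its zero set is $\{H=0,\ \varphi\le0\}=\{yz=0,\ y+z=\kappa\mu\}=\hat S_q$.

\Step{4} \emph{The functions $\Psi$ for $\Pi_L$ and $S_\infty$.} For $\Pi_L$, take $\alpha=e^{3\mu}$ and $\gamma=\frac32e^{3\mu}$. Then $g=0$, so \eqref{eq:cond} holds on $\RR^3$. Where $yz=0$ we have $\varphi=e^{3\mu}(1-y-z)$. Set
\[
\Psi_0:=\max\{yz,\ y+z-1,\ \varphi\},\qquad D:=[-L,L]^3 .
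\]
For $S_\infty$, take $\alpha=e^{-3/\mu}$ for $\mu>0$ and $\alpha=0$ for $\mu\le0$, and take $\gamma=Ce^\mu$. The functions $\alpha''$ and $\alpha'''$ are bounded and vanish for $\mu\le0$. Hence $g,g'\ge0$ for large $C$, and \eqref{eq:cond} holds on $\RR^3$. Where $yz=0$ and $\mu>0$ we have $\varphi=e^{-3/\mu}(1-(y+z)/\mu^2)$. Set
\[
\Psi_0:=\max\{yz,\ y+z+yz-\mu^2,\ \varphi\},\qquad D:=[0,1]^3 .
\]
In both cases $\Psi_0\ge0$ is separately convex in $U:=\{\dist_D<1/4\}$. By \eqref{eq:form2}, its zero set within $D$ is $\Pi_L$ or $S_\infty$, respectively. For large $C$, the function $\Psi:=[\Psi_0,C\dist_D]_U$ is separately convex, has linear growth, and vanishes exactly on this set.

\Step{5} \emph{The remaining hypotheses.} We check (ii) and (iii) of Lemma~\ref{lem:diag} for $\hat S_q$, $\Pi_L$ and $S_\infty$. On each branch $t\mapsto B_i(t)$, two coordinates $\xi_k,\xi_l$ are nonconstant affine functions of $t$. This gives (ii) for points on the same branch. For different branches and $n=3$, consider
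\[
B_1(a)-B_2(b)=\bigl(a-b-\sigma(a),\ a-b+\sigma(b),\ a-b\bigr).
\]
If two entries vanish, then $a=b$ and $\sigma(a)=0$, because $\sigma\ge0$. So the two points coincide. For $n=2$ the difference is $(-(\kappa-1)a-b,\ a+(\kappa-1)b)$, and both entries are nonzero unless $a=b=0$. This proves (ii).

Different branches meet only at $0$. At $A\ne0$, property (iii) thus holds with $h=\pm(\xi_k-A_k)(\xi_l-A_l)$. At the point $0$ of $\hat S_q$ or $S_\infty$, it holds with $h=-\sum_i\xi_i$.

By Lemma~\ref{lem:diag}, $\hat S_q$ is sequentially rigid in $L^q$, and $S_\infty$ and $\Pi_L$ are sequentially rigid. So is $\Pi$, since a bounded sequence approaching $\Pi$ approaches some $\Pi_L$. The lemma also applies, with every exponent, to a line $\RR B$ spanned by a diagonal matrix of rank at least two: take $\Psi=\dist_{\RR B}$ and quadratic $h$ as above.

\Step{6} \emph{The blow-ups.} Let $T$ be the limit of $(K-A_j)/r_j$. By symmetry, and after passing to a subsequence, we may assume $A_j=B_1(t_j)$.

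Let $K=S_q$. If a subsequence of $A_j/r_j$ converges to some $B$, then $T\subset\hat S_q-B$. Otherwise the other branches move off to infinity and $T\subset\RR B_1(1)$. By Step 5, $T$ is sequentially rigid in $L^q$, and hence in $L^{p,\infty}$ for every $p>q$. Theorem~\ref{thm:main} and Step 1 give $p_{S_q}=q$.

If $K=\Pi$, then $T=\RR\one$ or $T=c(\Pi+e_1)$ with $c>0$. Both sets are sequentially rigid.

Finally let $K=S_\infty$. By Lemma~\ref{lem:blow}(iii) and Step 5, we may assume $r_j\to0$. We may also assume $t_j\to t_0$ and $t_j^2/r_j\to c\in[0,\infty]$. Since $\mu(B_i(t))=t$, the points of $(K-A_j)/r_j$ in a fixed ball have parameter $t=t_j+r_j\tau$ with $\tau$ bounded. For these,
\[
\frac{B_i(t)-A_j}{r_j}=\tau(\one-2t_0e_i)-\frac{t_j^2}{r_j}(e_i-e_1)+o(1).
\]
If $c=\infty$, then $T\subset\RR(\one-2t_0e_1)$. If $c<\infty$, then $t_0=0$, and $T$ lies in $\RR\one$ for $c=0$ and in $c(\Pi+e_1)$ for $c>0$. In each case $T$ is sequentially rigid by Step 5.
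\end{proof}

\begin{remark}[Piecewise affine submanifolds]\label{rem:Lip}
For $q<2$, the set $S_q$ is an arc with one corner, and it satisfies \eqref{eq:LLP}. So a single corner already destroys the independence of $p$ proved in \cite[Cor.~1.4]{Bor}. As $q\to1$, these arcs are arbitrarily small Lipschitz perturbations of the segment from $\diag(-1,1)$ to $\diag(1,-1)$. Hence $\rho$ in Theorem~\ref{thm:stab} must depend on $p$, even when $K$ is a segment.

For $q\ge2$, let $K\subset\RR^{3\times3}\times\RR^{3\times3}=\RR^{6\times3}$ be the union of the segments joining $0$ to the points of the polygonal arc with consecutive vertices
\[
(B_1(1),0),\quad(0,\Id),\quad(B_2(1),0),\quad(0,-\Id),\quad(B_3(1),0),
\]
where the $B_i$ are the branches of $S_q$. Then $K$ is a piecewise affine disc with $S_q\times\{0\}\subset K\subset S_q\times\RR\,\Id$. The second inclusion shows that all its blow-ups are sequentially rigid in $L^q$, and the first that $p_K\ge q$. Thus every threshold in $(1,\infty)$ is attained by a compact piecewise affine arc or disc.
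\end{remark}

\begin{thebibliography}{99}
\small
\bibitem{AFS} K. Astala, D. Faraco and L. Sz\'ekelyhidi Jr., \emph{Convex integration and the $L^p$ theory of elliptic equations}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 7 (2008), 1--50.
\bibitem{Bor} M. Borken, \emph{A characterization of submanifolds of $\RR^{m\times n}$ satisfying optimal rigidity estimates}, arXiv:2609.13218 (2026).
\bibitem{BSV} N. Boros, L. Sz\'ekelyhidi Jr. and A. Volberg, \emph{Laminates meet Burkholder functions}, J. Math. Pures Appl. 100 (2013), 687--700.
\bibitem{Bur} D. L. Burkholder, \emph{Boundary value problems and sharp inequalities for martingale transforms}, Ann. Probab. 12 (1984), 647--702.
\bibitem{CM} N. Chaudhuri and S. M\"uller, \emph{Rigidity estimate for two incompatible wells}, Calc. Var. Partial Differential Equations 19 (2004), 379--390.
\bibitem{DS} C. De Lellis and L. Sz\'ekelyhidi Jr., \emph{Simple proof of two-well rigidity}, C. R. Math. Acad. Sci. Paris 343 (2006), 367--370.
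\bibitem{DHM} G. Dolzmann, N. Hungerb\"uhler and S. M\"uller, \emph{Uniqueness and maximal regularity for nonlinear elliptic systems of $n$-Laplace type with measure valued right hand side}, J. Reine Angew. Math. 520 (2000), 1--35.
\bibitem{Far} D. Faraco, \emph{Milton's conjecture on the regularity of solutions to isotropic equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 20 (2003), 889--909.
\bibitem{FZ} D. Faraco and X. Zhong, \emph{Geometric rigidity of conformal matrices}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 4 (2005), 557--585.
\bibitem{FS} C. Fefferman and E. M. Stein, \emph{$H^p$ spaces of several variables}, Acta Math. 129 (1972), 137--193.
\bibitem{FMP} I. Fonseca, S. M\"uller and P. Pedregal, \emph{Analysis of concentration and oscillation effects generated by gradients}, SIAM J. Math. Anal. 29 (1998), 736--756.
\bibitem{FJM} G. Friesecke, R. D. James and S. M\"uller, \emph{A theorem on geometric rigidity and the derivation of nonlinear plate theory from three-dimensional elasticity}, Comm. Pure Appl. Math. 55 (2002), 1461--1506.
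\bibitem{Fur} H. Furstenberg, \emph{Ergodic fractal measures and dimension conservation}, Ergodic Theory Dynam. Systems 28 (2008), 405--422.
\bibitem{Iwa} T. Iwaniec, \emph{Projections onto gradient fields and $L^p$-estimates for degenerated elliptic operators}, Studia Math. 75 (1983), 293--312.
\bibitem{LLP} X. Lamy, A. Lorent and G. Peng, \emph{Quantitative rigidity of differential inclusions in two dimensions}, Int. Math. Res. Not. (2024); arXiv:2208.08526.
\bibitem{LMM} J. Lee, P. F. X. M\"uller and S. M\"uller, \emph{Compensated compactness, separately convex functions and interpolatory estimates between Riesz transforms and Haar projections}, Comm. Partial Differential Equations 36 (2011), 547--601. Numbering as in arXiv:0902.2102.
\bibitem{Ler} A. K. Lerner, \emph{A pointwise estimate for the local sharp maximal function with applications to singular integrals}, Bull. Lond. Math. Soc. 42 (2010), 843--856.
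\bibitem{Lew} J. L. Lewis, \emph{On very weak solutions of certain elliptic systems}, Comm. Partial Differential Equations 18 (1993), 1515--1537.
\bibitem{MS} S. M\"uller and V. \v Sver\'ak, \emph{Convex integration for Lipschitz mappings and counterexamples to regularity}, Ann. of Math. (2) 157 (2003), 715--742.
\bibitem{Res} Yu. G. Reshetnyak, \emph{Liouville's conformal mapping theorem under minimal regularity hypotheses}, Sibirsk. Mat. Zh. 8 (1967), 835--840.
\bibitem{YZ1} B. Yan and Z. Zhou, \emph{Stability of weakly almost conformal mappings}, Proc. Amer. Math. Soc. 126 (1998), 481--489.
\bibitem{YZ2} B. Yan and Z. Zhou, \emph{$L^p$-mean coercivity, regularity and relaxation in the calculus of variations}, Nonlinear Anal. 46 (2001), 835--851.
\bibitem{Zha} K. Zhang, \emph{Quasiconvex functions, $SO(n)$ and two elastic wells}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 14 (1997), 759--785.
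\end{thebibliography}

\end{document}
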